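\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{Representing the free group factor \\ by non-treeable groups of any cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every real $t\geq 1$ we construct a finitely generated, non-treeable ICC group $\Gamma_t$ of fixed price $t$ and first $\ell^2$-Betti number $t-1$ such that $L(\Gamma_t)\cong L(\F_2)$. This disproves the conjecture of Popa and Shlyakhtenko that a group whose von Neumann algebra is a free group factor must be treeable. The case $t=1$ shows that the vanishing of the first $\ell^2$-Betti number is not a W$^*$-invariant.
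\end{abstract}
\maketitle

\section{Introduction.}

A countable group $G$ with infinite conjugacy classes (ICC) has an associated II$_1$ factor $L(G)$, and two groups are \emph{W$^*$-equivalent} when their factors are isomorphic. By Connes' theorem \cite{C76}, the infinite amenable ICC groups form a single W$^*$-equivalence class. The next class one would like to describe is that of the \emph{W$^*$-free} groups, those for which $L(G)$ is one of the interpolated free group factors $L(\F_s)$, $1<s\leq\infty$, of Dykema \cite{Dy94} and R\u{a}dulescu \cite{R94}.

Popa and Shlyakhtenko \cite{PS18} found, for each $t>1$, a group $G_t$ with $L(G_t)\cong L(\F_t)$. Their groups are infinitely generated and strongly treeable, and they have fixed price $t$, meaning that all their free probability measure preserving (pmp) actions have cost $t$. They conjectured that the W$^*$-free groups are exactly the non-amenable ICC treeable groups \cite[\S4.5]{PS18}. The conjecture gained support when Shlyakhtenko \cite{Sh26a} showed that orientable hyperbolic surface groups, which are treeable by \cite{CGMT21}, are W$^*$-free.

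OpenAI \cite{OAI26} has since proved that the factors $L(\F_s)$ are all isomorphic; see also \cite{Sh26b}. So the groups $G_t$ are all W$^*$-equivalent, and the value of the first $\ell^2$-Betti number $\beta_1^{(2)}$ cannot be read from the factor. Still, to our knowledge every W$^*$-free group found so far is treeable, and so has cost greater than $1$ and $\beta_1^{(2)}>0$. Whether W$^*$-equivalence preserves the vanishing of $\beta_1^{(2)}$ is recorded as open in \cite[\S1]{Sh26b}. We show that none of these features is forced by the factor.

\begin{theorem}\label{main}
For every real number $t\geq1$ there is a finitely generated ICC group $\Gamma_t$ with the following properties.
\begin{enumerate}
\item[(a)] $L(\Gamma_t)\cong L(\F_\infty)$, and thus $L(\Gamma_t)\cong L(\F_s)$ for all $1<s\leq\infty$.
\item[(b)] $\Gamma_t$ has fixed price $t$, and $\beta_1^{(2)}(\Gamma_t)=t-1$.
\item[(c)] $\Gamma_t$ is not treeable. In particular, it is not measure equivalent to any free group.
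\end{enumerate}
\end{theorem}

The interval $[1,\infty)$ contains the cost of every infinite finitely generated group, so the range of $t$ is the largest possible. At the endpoint we get a group $\Gamma_1$ with $\beta_1^{(2)}(\Gamma_1)=0$ and $L(\Gamma_1)\cong L(\F_2)$. This group is sofic, and by \cite{Sh21} no finitely presented sofic group has these two properties.

The construction starts, like that of \cite{PS18}, from generators that commute with large finite subgroups of a fixed amenable group. A generator commuting with $P$ contributes only $1/|P|$ to the cost. Instead of accumulating such generators, we keep a fixed number of them and repeatedly exchange them for cheaper ones. Each exchange is a surjective, non-injective homomorphism, which can be made as close as we wish to an isomorphism of the group factors. In the direct limit the factor is unchanged, while the cost of these generators has disappeared. Torsion generators left behind along the way bring the cost up to $t$.

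The analytic mechanism comes from \cite{OAI26}: a cocycle that is small on the generators but close to a point mass on a long word drives a flow, which is followed by a Nielsen move. We use it over a finite subgroup, together with the Baire category argument of \cite{Sh26a,Sh26b}, and we prove everything we need from these papers. The new steps are Lemma~\ref{cocycle}, in which words in cheap generators imitate a more expensive one, and the use of the resulting quotient maps to build the groups.

Section 2 contains the construction and the proof of (a). Parts (b) and (c) are proved in Section 3. Section 4 gives some consequences and lists what remains open, notably the other half of the conjecture of \cite{PS18}.

\section{A family of finitely generated W$^*$-free groups.}

In this section we single out the homomorphisms that can be approximated by isomorphisms of group von Neumann algebras, and produce enough surjective ones to form the groups $\Gamma_t$.

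\subsection{Adjoining generators}\label{notation}
Let $Q=S_3\wr\Z=(\bigoplus_{i\in\Z}S_3)\rtimes\langle\sigma\rangle$. This group is finitely generated, solvable and ICC. Let $z_i$ be a transposition in the $i$-th copy of $S_3$, with $\sigma z_i\sigma^{-1}=z_{i-1}$. For $m\geq0$ put
\[
P_m=\langle z_1,\dots,z_m\rangle,\qquad |P_m|=2^m,
\]
and let $K_m\cong P_m\times S_3$ be generated by $P_m$ and the $(m+1)$-st copy of $S_3$. Thus $P_{m+1}$ has index $3$ in $K_m$.

Throughout this section, the groups under study are countable and contain a distinguished copy of $Q$, and homomorphisms between them are the identity on $Q$. Isomorphisms between their von Neumann algebras are trace-preserving and are the identity on $L(Q)$. We identify a group element with its canonical unitary.

For such a group $G$ and $0\leq n\leq\infty$, define
\begin{gather*}
G[m;n]=G*_{P_m}(P_m\times\F_n),\qquad G[m]=G[m;1],\\
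G\{m\}=\langle\, G,\kappa\mid \kappa^3=e,\ [\kappa,P_m]=e,\ z_{m+1}\kappa z_{m+1}=\kappa^{-1}\rangle=G*_{P_{m+1}}K_m',
\end{gather*}
where $K'_m$ is a second copy of $K_m$. We say that $G[m]$ is obtained by adjoining a \emph{free generator of level $m$}, and $G\{m\}$ by adjoining a \emph{torsion generator of level $m$}. The order in which generators are adjoined is irrelevant.

We will often use that, for a subgroup $P\subset G$,
\begin{equation}\label{semidirect}
G*_P(P\times\F_n)=\F(I)\rtimes G,
\end{equation}
where $I$ is the disjoint union of $n$ copies of $G/P$ and $G$ permutes the basis $I$ of the free group $\F(I)$.

\begin{definition}
A set $\Pi$ of homomorphisms $G\to H$ is \emph{admissible} if for every finite $E\subset G$ and $\varepsilon>0$ there are $\pi\in\Pi$ and an isomorphism $\theta:L(G)\to L(H)$ such that
\[
\|\theta(g)-\pi(g)\|_2<\varepsilon\qquad(g\in E).
\]
A single homomorphism $\pi$ is admissible if $\{\pi\}$ is.
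\end{definition}

For an inclusion, this is the automorphism approximation property of \cite{Sh26b}, relative to $L(Q)$. Group isomorphisms are admissible. If $\Pi$ and $\Pi'$ are composable admissible sets, then $\Pi'\circ\Pi$ is admissible: choose $\pi$ for $(E,\varepsilon/2)$ and then $\pi'$ for $(\pi(E),\varepsilon/2)$. The next lemma, an intertwining argument of a familiar kind, handles infinite compositions.

\begin{lemma}\label{limit}
Let $\Pi_k$ be an admissible set of homomorphisms $G_k\to G_{k+1}$, for $k\geq0$. Let $E\subset G_0$ be finite and $\varepsilon>0$. One can choose $\pi_k\in\Pi_k$ so that, if $\Gamma=\varinjlim(G_k,\pi_k)$ and $g\mapsto\bar g$ denotes the canonical maps into $\Gamma$, there is an isomorphism $\theta:L(G_0)\to L(\Gamma)$ with $\|\theta(g)-\bar g\|_2<\varepsilon$ for $g\in E$.
\end{lemma}

\begin{proof}
Fix an enumeration of each $G_k$ and a $\|\cdot\|_2$-dense sequence $(x_i)_{i\geq1}$ in $M=L(G_0)$. We choose inductively isomorphisms $\psi_k:L(G_k)\to M$, finite sets $E_k\subset G_k$ and numbers $\varepsilon_k>0$, starting with $\psi_0=\mathrm{id}$, $E_0=E$, $\varepsilon_0=\varepsilon/2$.

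Given $\psi_k,E_k,\varepsilon_k$, take $\pi_k\in\Pi_k$ and $\theta_k:L(G_k)\to L(G_{k+1})$ as in the definition of admissibility for $(E_k,\varepsilon_k)$. Put $\psi_{k+1}=\psi_k\theta_k^{-1}$, so that
\begin{equation}\label{cauchy}
\|\psi_{k+1}(\pi_k(g))-\psi_k(g)\|_2<\varepsilon_k\qquad(g\in E_k).
\end{equation}
Given $\psi_k$ with $k\geq1$, choose $p_{k,i}\in\C[G_k]$ with $\|\psi_k(p_{k,i})-x_i\|_2<1/k$ for $i\leq k$. Let $E_k$ contain $\pi_{k-1}(E_{k-1})$, the supports of the $p_{k,i}$, and the images of the first $k$ elements of each of $G_0,\dots,G_k$. Take $\varepsilon_k\leq\varepsilon_{k-1}/2$ so small that $\varepsilon_k\|p_{k,i}\|_{\ell^1}\leq1/k$ for $i\leq k$.

Let $g\in G_j$ have image $g_k$ in $G_k$. Then $g_k\in E_k$ for all large $k$, so by \eqref{cauchy} the unitaries $\psi_k(g_k)$ converge in $\|\cdot\|_2$ to a unitary $\rho(\bar g)\in M$, which depends only on $\bar g$. The map $\rho$ is a homomorphism. If $\bar g\neq e$ then $g_k\neq e$ for all $k$, so $\tau(\rho(\bar g))=0$. Hence $\rho$ extends to a trace-preserving embedding $L(\Gamma)\to M$ fixing $L(Q)$.

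Summing \eqref{cauchy} gives $\|\rho(\bar g)-\psi_k(g)\|_2<2\varepsilon_k$ for $g\in E_k$. Therefore $\|\rho(\bar p_{k,i})-x_i\|_2\leq3/k$ for $i\leq k$, and $\rho$ is onto. Take $\theta=\rho^{-1}$.
\end{proof}

\subsection{Absorbing one generator}
A \emph{cocycle} $D:G\to\R[G/P]$ is a map into the finitely supported real functions on $G/P$ with $D(gh)=D(g)+gD(h)$. We write $\|\cdot\|_2$ also for the $\ell^2$-norm, and $\delta_P$ for the point mass at the trivial coset. The following lemma is a version over $P_m$ of the flow in \cite[\S3]{OAI26}. The exponentiation argument goes back to Voiculescu \cite{V02}.

\begin{lemma}\label{flow}
Let $G$ be finitely generated, let $P=P_m$, and let $c$ be the new generator of $G[m]$. If $D:G\to\R[G/P]$ is a cocycle vanishing on $Q$, then there is an automorphism $\alpha$ of $L(G[m])$ such that for all $g\in G$,
\[
\|\alpha(g)-g\|_2\leq2\|D(g)\|_2,\qquad \|\alpha(g)-cg\|_2\leq2\|D(g)-\delta_P\|_2 .
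\]
\end{lemma}

\begin{proof}
Let $S=\arg(c)$, which is uniformly distributed on $[-\pi,\pi]$ and commutes with $P$. For $x=gP$ put $S_x=gSg^{-1}$. By \eqref{semidirect} the $S_x$ are free, and they are centered. So for $\xi\in\R[G/P]$ the self-adjoint element $s(\xi)=\sum_x\xi(x)S_x$ satisfies
\[
\|s(\xi)\|_2=\tfrac{\pi}{\sqrt3}\|\xi\|_2\leq2\|\xi\|_2,\qquad gs(\xi)g^{-1}=s(g\xi).
\]
Being free and diffuse, the $S_x$ generate a free associative algebra $\mathcal B$. The algebra $\mathcal A=\bigoplus_{g\in G}\mathcal Bg$ is therefore the universal algebra generated by $\C[G]$ and an element $S$ commuting with $P$. Since $D$ is a real cocycle vanishing on $P$, the formulas
\[
\partial(S)=0,\qquad\partial(g)=i\,s(D(g))\,g
\]
define a $*$-derivation of $\mathcal A$. It satisfies $\partial(S_{gP})=i[s(D(g)),S_{gP}]$.

We claim that $\tau\circ\partial=0$. For $g\neq e$, the space $\mathcal Bg$ is $\partial$-invariant and $\tau$ vanishes on it. On a given element of $\mathcal B$, the derivation $\partial$ agrees with a finite linear combination of derivations $\partial_{x,y}$, $x\neq y$, where $\partial_{x,y}$ sends $S_x$ to $i[S_y,S_x]$ and kills the other variables. Replacing $S_x$ by $e^{irS_y}S_xe^{-irS_y}$ leaves the family free, with the same marginals. Differentiating at $r=0$ gives $\tau\circ\partial_{x,y}=0$, which proves the claim.

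Use as letters $S/\pi$ and the elements of a finite symmetric generating set of $G$. All of them are contractions. There are $C,\ell\geq1$ such that $\partial$ of any letter is a linear combination of words of length at most $\ell+1$, with coefficients of $\ell^1$-norm at most $C$. For a word $p$ of length $n$ this gives
\[
\|\partial^k(p)\|\leq C^k\,n(n+\ell)\cdots(n+(k-1)\ell).
\]
Thus $\alpha_r(p)=\sum_kr^k\partial^k(p)/k!$ converges absolutely for $|r|<1/(C\ell)$ and every $p\in\mathcal A$. It defines a trace-preserving $*$-homomorphism $\mathcal A\to L(G[m])$, which extends normally to $L(G[m])$. Absolute convergence gives $\alpha_r\alpha_{r'}=\alpha_{r+r'}$ when $|r|+|r'|<1/(C\ell)$. Hence these maps extend to a one-parameter group of automorphisms fixing $S$ and $L(Q)$, with $\frac{d}{dr}\alpha_r(p)=\alpha_r(\partial p)$ for $p\in\mathcal A$. In particular,
\[
\tfrac{d}{dr}\alpha_r(g)=i\alpha_r\big(s(D(g))g\big),\qquad
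\tfrac{d}{dr}\big(e^{-irS}\alpha_r(g)\big)=ie^{-irS}\alpha_r\big(s(D(g)-\delta_P)g\big).
\]
Integrate over $[0,1]$ and take $\alpha=\alpha_1$.
\end{proof}

\begin{definition}
A group $G$ is \emph{$m$-rich} if $G=G^\circ[m+1;145]$ for some finitely generated group $G^\circ\supset Q$. We call the $145$ adjoined generators $b_0,\dots,b_{144}$ the \emph{reservoir}.
\end{definition}

If finitely many free or torsion generators are adjoined to an $m$-rich group, the result is $m$-rich with the same reservoir. Note that the reservoir has level $m+1$, whereas the next lemma concerns level $m$.

\begin{lemma}\label{cocycle}
Let $G$ be $m$-rich and $P=P_m$. There are elements $w_n\in\langle Q,b_0,\dots,b_{144}\rangle$ commuting with $P$, and cocycles $D_n:G\to\R[G/P]$ vanishing on $Q$, such that
\[
\|D_n(w_n)-\delta_P\|_2\to0\qquad\text{and}\qquad\|D_n(g)\|_2\to0\quad\text{for every }g\in G.
\]
\end{lemma}

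\begin{proof}
Put $d=144$, $z=z_{m+1}$ and $y=\sigma b_0\sigma^{-1}$. The element $y$ commutes with $\sigma P_{m+1}\sigma^{-1}=\langle z_0,\dots,z_m\rangle$, hence with $P$. Since $\sigma^{-1}z\sigma=z_{m+2}\notin P_{m+1}$, the cosets $P_{m+1}$, $\sigma P_{m+1}$ and $z\sigma P_{m+1}$ are distinct. So in the decomposition $G=\F(I)\rtimes G^\circ$ of \eqref{semidirect}, the elements $b_0,\dots,b_d,y,zyz$ are distinct members of the basis $I$. Conjugation by $z$ fixes the $b_j$ and exchanges the last two. Consequently
\[
H:=\langle z,b_0,\dots,b_d,y\rangle=B*\langle y\rangle,\qquad\text{where }B=\langle z\rangle\times\F(b_0,\dots,b_d).
\]
The group $H$ commutes with $P$, and $H\cap P=\{e\}$ because $H\cap G^\circ=\langle z\rangle$. We may therefore regard $\R[H]$ as an $H$-invariant subspace of $\R[G/P]$, isometrically. On it $P$ acts trivially, and $1$ corresponds to $\delta_P$.

Fix $n\geq1$. For $1\leq k\leq dn$ let $y_k=y^kb_0y^{-k}$, and let $j(k)\in\{1,\dots,d\}$ be congruent to $k$ modulo $d$. Set
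\[
v_1=y_1,\qquad v_{k+1}=v_k\,b_{j(k)}\,y_{k+1},\qquad w_n=v_{dn}\,b_{j(dn)}.
\]
The group generated by $B$ and the $y_k$ is $B*\F(y_1,\dots,y_{dn})$. The triangular substitution $y_k\mapsto v_k$ is an automorphism of this group fixing $B$. So $z,v_1,\dots,v_{dn}$ generate $\langle z\rangle*\F(v_1,\dots,v_{dn})$, and the $2dn$ elements $v_k$, $zv_kz$ form a basis of a free group.

In $\R[H]$ define
\[
T_j=\sum_{j(k)=j}v_k\quad(1\leq j\leq d),\qquad A=\frac1{dn}\sum_{j=1}^dT_j(1+z)T_j^*.
\]
Then
\[
dn\,(A-1)=\sum_{j(k)=j(l),\ k\neq l}v_kv_l^{-1}+\Big(\sum_{j(k)=j(l)}v_k(zv_lz)^{-1}\Big)z .
\]
Each of the two sums consists of at most $dn^2$ distinct reduced words of length two in the above basis. Haagerup's inequality \cite{H79} says that $\|f\|\leq3\|f\|_2$ for $f$ supported on such words. Hence $\|A-1\|\leq6/\sqrt d=1/2$.

Let $X=\sum_{i=0}^{n-1}(1-A)^i$, so that $\|X\|\leq2$, and put
\[
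h_j=\frac1{dn}(1+z)T_j^*X\in\R[H].
\]
Each $h_j$ is invariant under $P_{m+1}=P\times\langle z\rangle$. This is the condition imposed by the relations $[b_j,P_{m+1}]=e$, so there is a cocycle $D_n$ that vanishes on $G^\circ$ and on $b_0$ and has $D_n(b_j)=h_j$ for $1\leq j\leq d$. It vanishes on the $y_k$, and therefore
\[
D_n(w_n)=\sum_kv_kh_{j(k)}=\sum_jT_jh_j=AX=1-(1-A)^n .
\]
Thus $\|D_n(w_n)-\delta_P\|_2\leq2^{-n}$. Also $\|h_j\|_2\leq\frac{2}{dn}\|T_j^*\|_2\|X\|\leq\frac{4}{d\sqrt n}$. So $D_n\to0$ on a generating set of $G$, and hence at every element of $G$.
\end{proof}

\begin{proposition}\label{absorb}
Let $G$ be $m$-rich, and let $c$ be the new generator of $G[m]$. Let $r_n:G[m]\to G$ be the retraction with $r_n(c)=w_n$, where $w_n$ is given by Lemma~\ref{cocycle}. Then:
\begin{enumerate}
\item[(a)] the inclusion $G\to G[m]$ is admissible;
\item[(b)] the set $\{r_n:n\geq1\}$ is admissible.
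\end{enumerate}
\end{proposition}

\begin{proof}
Let $\alpha_n$ be the automorphism that Lemma~\ref{flow} associates with $D_n$. Since $w_n$ commutes with $P_m$, there is an automorphism $\nu_n$ of $G[m]$ that fixes $G$ and sends $c$ to $cw_n^{-1}$. Put $\gamma_n=\nu_n\alpha_n$. As $\nu_n(cw_n)=c$, the two lemmas give $\|\gamma_n(g)-g\|_2\to0$ for $g\in G$, and $\|\gamma_n(w_n)-c\|_2\to0$. By multiplicativity,
\begin{equation}\label{almost}
\|\gamma_n(r_n(g))-g\|_2\to0\qquad\text{for every }g\in G[m].
\end{equation}

(a) The trace-preserving embeddings $L(G)\to L(G[m])$ fixing $L(Q)$ form a completely metrizable space under pointwise $\|\cdot\|_2$-convergence. Let $\mathcal X$ be the closure in it of the restrictions $\gamma|_{L(G)}$ of automorphisms $\gamma$ of $L(G[m])$. For $x\in L(G[m])$ and $\varepsilon>0$, the set
\[
\{\varphi\in\mathcal X:\operatorname{dist}_2(x,\varphi(L(G)))<\varepsilon\}
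\]
is open. It is also dense. Indeed, $\gamma\gamma_n|_{L(G)}\to\gamma|_{L(G)}$, while \eqref{almost} shows that
\[
\operatorname{dist}_2\big(x,\gamma\gamma_n(L(G))\big)=\operatorname{dist}_2\big(\gamma^{-1}(x),\gamma_n(L(G))\big)\to0 .
\]
By Baire's theorem the surjective embeddings are dense in $\mathcal X$, and $\mathcal X$ contains the inclusion.

(b) Given a finite $E\subset G[m]$ and $\varepsilon>0$, choose $n$ so that the norm in \eqref{almost} is less than $\varepsilon/2$ on $E$. By (a) there is an isomorphism $\varphi:L(G)\to L(G[m])$ that moves the elements of $r_n(E)$ by less than $\varepsilon/2$. Then $\theta=(\gamma_n\varphi)^{-1}$ satisfies $\|\theta(g)-r_n(g)\|_2=\|g-\gamma_n\varphi(r_n(g))\|_2<\varepsilon$ for $g\in E$.
\end{proof}

\subsection{Generators of arbitrary level}
To adjoin other generators we first stabilize by $\F_\infty$. Part (a) below is a simple case of the semicircular method of \cite[\S2]{PS18}. The unitary correction of a stable letter in part (b) is a standard device for HNN extensions; see \cite{U08}.

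\begin{lemma}\label{stable}
Let $G\supset Q$ be countable, let $P\subset Q$ be finite and let $m\geq0$. There are isomorphisms, equal to the identity on $L(G)$,
\begin{enumerate}
\item[(a)] $L(G*_P(P\times\F_\infty))\cong L(G*\F_\infty)\cong L\big((G*_P(P\times\Z))*\F_\infty\big)$;
\item[(b)] $L(G\{m\}*\F_\infty)\cong L(G*\F_\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each of the three groups has the form $\F(I)\rtimes G$ for a $G$-set $I$. Apply to every Haar generator of $L(\F(I))$ the same Borel isomorphism onto a semicircular variable. This identifies $L(\F(I)\rtimes G)$ with $\Phi(\ell^2_\R(I))\rtimes G$, where $\Phi$ is the free Gaussian functor \cite{VDN92}. So it suffices to show that the three orthogonal representations are equivalent. If $\lambda_P$ and $\lambda$ denote the representations on $\ell^2_\R(G/P)$ and $\ell^2_\R(G)$, they are $\lambda_P^{\oplus\infty}$, $\lambda^{\oplus\infty}$ and $\lambda_P\oplus\lambda^{\oplus\infty}$.

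Since $L(Q)$ is a factor, the infinite multiples of the nonzero $L(Q)$-modules $\ell^2(Q/P)$ and $\ell^2(Q)$ are unitarily equivalent. Forgetting the complex structure and inducing to $G$ gives $\lambda_P^{\oplus\infty}\cong\lambda^{\oplus\infty}$. Then also $\lambda_P\oplus\lambda^{\oplus\infty}\cong\lambda_P^{\oplus\infty}$.

(b) Write $K=K_m$, $G'=G*\F_\infty$ and $H=G\{m\}*\F_\infty=G'*_{P_{m+1}}K'$. Let $k\mapsto k'$ be the identification of $K\subset Q$ with its copy $K'$. Form the HNN extension
\[
H^+=\langle H,c\mid ckc^{-1}=k'\ (k\in K)\rangle .
\]
Eliminating $K'$ from this presentation shows that $H^+=G'[m+1]$.

The free product $H$ is ICC. So the two trace-preserving embeddings of the finite-dimensional algebra $L(K)$ in $L(H)$ are unitarily conjugate: $vkv^*=k'$ for some unitary $v\in L(H)$ and all $k\in K$. The unitary $y=v^*c$ commutes with $L(K)$, and together with $L(H)$ it generates $L(H^+)$. We claim that
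\begin{equation}\label{britton}
\tau(x_0y^{n_1}x_1\cdots y^{n_l}x_l)=0
\end{equation}
whenever $l\geq1$, all $n_i\neq0$, all $x_i\in L(H)$, and $x_1,\dots,x_{l-1}\perp L(K)$. After substituting $y=v^*c$, consecutive stable letters of opposite sign occur only as $cx_ic^{-1}$ with $x_i\perp L(K)$, or as $c^{-1}(vx_iv^*)c$ with $vx_iv^*\perp L(K')$. Approximating the coefficients boundedly by elements of $\C[H]$ with the same orthogonality, we get \eqref{britton} from Britton's lemma.

Commutation with $L(K)$ and \eqref{britton} determine the joint distribution of $y$ and $L(H)$. Both also hold for the generator of $\Z$ in $H*_K(K\times\Z)$. Hence $L(H^+)\cong L(H*_K(K\times\Z))$ by an isomorphism fixing $L(H)$. Using (a) twice, and $\F_\infty*\F_\infty\cong\F_\infty$, we obtain
\[
L(H)\cong L(H*\F_\infty)\cong L\big((H*_K(K\times\Z))*\F_\infty\big)\cong L(H^+*\F_\infty)\cong L(G'*\F_\infty)\cong L(G').
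\]
Each of these isomorphisms fixes $L(G)$.
\end{proof}

\begin{corollary}\label{inclusion}
Let $G$ be $m$-rich. Then the inclusion $G\to G*\F_\infty$ is admissible. So is the inclusion $G\to H$, whenever $H$ is obtained from $G$ by adjoining finitely many free or torsion generators of any levels.
\end{corollary}

\begin{proof}
The groups $G[m;k]$, $k<\infty$, are $m$-rich. By Proposition~\ref{absorb}(a) and Lemma~\ref{limit}, the inclusion $G\to G[m;\infty]$ is admissible. Lemma~\ref{stable}(a) now gives the first assertion.

The first assertion applies to $H$ as well. Given a finite $E\subset G$ and $\varepsilon>0$, choose isomorphisms $\theta_1:L(G)\to L(G*\F_\infty)$ and $\theta_2:L(H)\to L(H*\F_\infty)$ that move the elements of $E$ by less than $\varepsilon/2$. Repeated use of Lemma~\ref{stable} gives an isomorphism $\Theta:L(G*\F_\infty)\to L(H*\F_\infty)$ fixing $L(G)$. Then $\theta_2^{-1}\Theta\theta_1$ moves the elements of $E$ by less than $\varepsilon$.
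\end{proof}

\subsection{Passing to cheaper generators}
We can now raise the level of a free generator by a surjection, with the option of leaving a torsion generator behind.

\begin{proposition}\label{exchange}
Let $G$ be $m$-rich, and let $H$ be either $G[m+2]$ or $G[m+2]\{m\}$. There is an admissible set of surjective homomorphisms $G[m]\to H$.
\end{proposition}

\begin{proof}
Let $a$ be the new generator of $G[m]$. Let $a'$ and $\kappa$ be the new free and torsion generators of $H$, with $\kappa=e$ in the first case. The element $x=a'\kappa$ commutes with $P_m$. Consider the compositions
\[
G[m]\hookrightarrow H[m]\xrightarrow{\ a\mapsto xa\ }H[m]\xrightarrow{\ r_n\ }H .
\]
The first map is admissible by Corollary~\ref{inclusion}. The second is an automorphism fixing $H$. The retractions $r_n$ are those of Proposition~\ref{absorb}(b) for the $m$-rich group $H$, with the reservoir of $G$. So the compositions form an admissible set.

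The $n$-th composition is the identity on $G$ and sends $a$ to $xw_n$. Since $w_n\in G$, its image contains $x$. As $z=z_{m+1}$ commutes with $a'$, the image also contains
\[
x^{-1}zxz=\kappa^{-1}z\kappa z=\kappa^{-2}=\kappa .
\]
It therefore contains $a'$, and is all of $H$.
\end{proof}

\subsection{The groups $\Lambda_t$ and $\Gamma_t$}\label{groups}
Fix $t\geq1$ and an integer $N\geq145$ with $2N>3(t-1)$. The binary expansion of $3(t-1)/N$ provides $j_m\in\{0,N\}$ such that
\begin{equation}\label{digits}
t-1=\sum_{m\geq0}\frac{j_m}{3\cdot2^m}.
\end{equation}
Let $G^t_k$ be obtained from $Q$ by adjoining
\begin{itemize}
\item $N$ free generators of level $k$ and $N$ free generators of level $k+1$;
\item $j_m$ torsion generators of level $m$, for each $m<k$.
\end{itemize}
Apply Proposition~\ref{exchange} with $m=k$ to each free generator of level $k$ in turn, taking the reservoir among those of level $k+1$. Use the first option if $j_k=0$ and the second if $j_k=N$. This gives an admissible set of surjections $G^t_k\to G^t_{k+1}$. Choose one surjection for each $k$ according to Lemma~\ref{limit}, and put
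\[
\Lambda_t=\varinjlim G^t_k,\qquad\Gamma_t=\Lambda_t*_Q\Lambda_1 .
\]
Here $Q$ embeds in the limits because all the maps are the identity on $Q$. The second amalgamand is there to rule out treeability when $t>1$.

\begin{theorem}\label{factor}
The groups $\Lambda_t$ and $\Gamma_t$ are finitely generated and ICC. Their von Neumann algebras are isomorphic to $L(Q*\F_\infty)$ by isomorphisms fixing $L(Q)$, and hence are isomorphic to $L(\F_\infty)$.
\end{theorem}

\begin{proof}
The group $\Lambda_t$ is a quotient of the finitely generated group $G^t_0=Q[0;N][1;N]$, so $\Lambda_t$ and $\Gamma_t$ are finitely generated. Since $G_0^t$ is $0$-rich, Lemma~\ref{limit}, Corollary~\ref{inclusion} and Lemma~\ref{stable} give, in this order,
\[
L(\Lambda_t)\cong L(G^t_0)\cong L(G^t_0*\F_\infty)\cong L(Q*\F_\infty).
\]
These isomorphisms fix $L(Q)$, so
\[
L(\Gamma_t)=L(\Lambda_t)*_{L(Q)}L(\Lambda_1)\cong L\big((Q*\F_\infty)*_Q(Q*\F_\infty)\big)\cong L(Q*\F_\infty).
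\]
Finally, $L(Q)$ is the hyperfinite II$_1$ factor $R$ by \cite{C76}, and $R*L(\F_\infty)\cong L(\F_\infty)$ by \cite{Dy93,Dy94}. This algebra is a factor, so the groups are ICC.
\end{proof}

Together with the isomorphism of all the $L(\F_s)$ \cite{OAI26}, this proves Theorem~\ref{main}(a). That isomorphism is also implicit in the above. Indeed, $L(G_0^t)\cong L(\F_{1+3N/2})$ by \cite[Proposition~2.7]{PS18}, and the factors $L(\F_s)$, $1<s\leq\infty$, are either all isomorphic or pairwise non-isomorphic \cite[Corollary~4.7]{R94}.

\section{Cost and treeability of the groups $\Gamma_t$.}

We follow the terminology of \cite{Ga00}. In particular, a group is \emph{treeable} if at least one of its free pmp actions has a treeable orbit relation. We will use the following results.

\begin{enumerate}
\item[(i)] A free pmp action of an infinite amenable group has cost $1$ \cite{OW80,Ga00}. All $\ell^2$-Betti numbers of such a group vanish \cite{CG86}.
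\item[(ii)] A free pmp action of an infinite group $\Gamma$ has cost at least $1+\beta_1^{(2)}(\Gamma)$ \cite{Ga02}.
\item[(iii)] If $A$ is infinite and $C$ is finite, then $\beta_1^{(2)}(A*_CB)=\beta_1^{(2)}(A)+\beta_1^{(2)}(B)-|B|^{-1}+|C|^{-1}$, where $|B|^{-1}=0$ for infinite $B$ \cite{CG86,L02}.
\item[(iv)] If finitely generated groups $H_k$ converge to $\Gamma$ in the space of marked groups, then $\beta_1^{(2)}(\Gamma)\geq\limsup_k\beta_1^{(2)}(H_k)$ \cite{Pi06}.
\item[(v)] A non-amenable group of cost $1$ is not treeable, and subrelations of treeable relations are treeable \cite{Ga00}. Treeability of groups is invariant under measure equivalence \cite{Ga05}.
\end{enumerate}

\subsection{Weights}
Give a free generator of level $m$ the weight $|P_m|^{-1}=2^{-m}$. Give a torsion generator of level $m$ the weight
\[
|P_{m+1}|^{-1}-|K_m|^{-1}=\frac1{3\cdot2^m}.
\]
If $H$ is obtained from $Q$ by adjoining finitely many generators, let $\omega(H)$ be the sum of their weights. By (i) and (iii), $\beta_1^{(2)}(H)=\omega(H)$.

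\begin{proposition}\label{cost}
Let each $H_k$ be obtained from $Q$ by adjoining finitely many free or torsion generators, and suppose that $\omega(H_k)\to\omega$. Let $\Gamma$ be the direct limit of a sequence of surjections $H_k\to H_{k+1}$ that are the identity on $Q$. Then $\Gamma$ has fixed price $1+\omega$, and $\beta_1^{(2)}(\Gamma)=\omega$.
\end{proposition}

\begin{proof}
Consider any free pmp action $\Gamma\curvearrowright X$, and fix $k$. The group $\Gamma$ is generated by $Q$ and the images of the generators adjoined in $H_k$. By (i), the orbit relation of $Q$ has cost $1$. We show that each further generator can be added to a graphing of it at a cost no greater than its weight.

Let $a$ be the image of a free generator of level $m$. Let $Y$ be a fundamental domain for $P_m$, which has measure $2^{-m}$. Since $a(py)=p(ay)$ for $p\in P_m$ and $y\in Y$, it is enough to add the restriction $a|_Y$.

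For a torsion generator of level $m$, let $\bar K\supset P_{m+1}$ be the image in $\Gamma$ of the corresponding group $K_m'$. Each $\bar K$-orbit is a union of $[\bar K:P_{m+1}]$ orbits of $P_{m+1}$. Joining these by $[\bar K:P_{m+1}]-1$ edges costs $|P_{m+1}|^{-1}-|\bar K|^{-1}$, which is at most the weight.

The action therefore has cost at most $1+\omega(H_k)$ for every $k$, and so at most $1+\omega$.

For the lower bound, mark all the groups by the images of a finite generating set of $H_0$. A word is trivial in $\Gamma$ exactly when it is trivial in $H_k$ for all large $k$. So $H_k\to\Gamma$ as marked groups, and (iv) gives $\beta_1^{(2)}(\Gamma)\geq\omega$. By (ii),
\[
1+\omega\leq1+\beta_1^{(2)}(\Gamma)\leq\operatorname{cost}(\Gamma\curvearrowright X)\leq1+\omega. \qedhere
\]
\end{proof}

\begin{corollary}
The group $\Gamma_t$ has fixed price $t$ and $\beta_1^{(2)}(\Gamma_t)=t-1$. It is not treeable, and it is not measure equivalent to a free group.
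\end{corollary}

\begin{proof}
By \eqref{digits},
\[
\omega(G^t_k)=N\big(2^{-k}+2^{-k-1}\big)+\sum_{m<k}\frac{j_m}{3\cdot2^m}\longrightarrow t-1 .
\]
The group $\Gamma_t$ is the direct limit, along surjections, of the groups $G^t_k*_QG^1_k$. Their weights are $\omega(G^t_k)+\omega(G^1_k)$ and also tend to $t-1$. Proposition~\ref{cost} gives the first assertion.

The same proposition shows that $\Lambda_1$ has fixed price $1$. It is non-amenable, since $L(\Lambda_1)\cong L(\F_\infty)$. By (v) it is not treeable, and neither is the larger group $\Gamma_t$. Free groups are treeable, so the last assertion also follows from (v).
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Further remarks}

\subsection{W$^*$-subordination and measure equivalence}
In \cite{P18} and \cite[\S4.5]{PS18} it is suggested that three classes of groups coincide:
\begin{itemize}
\item the class $\mathrm W^*_{leq}(\F_2)$ of groups whose von Neumann algebra embeds in $L(\F_2)$;
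\item the class $\mathrm{ME}_{leq}(\F_2)$ of groups with a free pmp action whose orbits lie inside those of a free action of $\F_2$;
\item the class $\mathcal{VC}$ of groups whose free cocycle actions on II$_1$ factors all untwist.
\end{itemize}
Groups in the second class are treeable. So the $\Gamma_t$ belong to the first class and not to the second, and the suggestion fails. Theorem~\ref{main} also extends to $t=\infty$, necessarily without finite generation, by taking $\Gamma_\infty=\Gamma_1*\F_\infty$.

\subsection{Other properties of the groups $\Gamma_t$}
The group $\Gamma_1$ has the same $\ell^2$-Betti numbers as an infinite amenable group, and it marks the limit of a known obstruction to W$^*$-freeness.

\begin{proposition}
\begin{enumerate}
\item[(a)] Each $\Gamma_t$ is sofic, and $\beta_n^{(2)}(\Gamma_t)=0$ for all $n\geq2$.
\item[(b)] For no $n\geq1$ is the vanishing of $\beta_n^{(2)}$ preserved by W$^*$-equivalence of finitely generated ICC groups.
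\item[(c)] The group $\Gamma_1$ is finitely generated and sofic with $\beta_1^{(2)}(\Gamma_1)=0$, but $L(\Gamma_1)$ is not strongly $1$-bounded. The group $\Gamma_1$ is not finitely presented.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Write $\Gamma_t=\varinjlim H_k$ with $H_k=G^t_k*_QG^1_k$. Each $H_k$ has the form $W\rtimes Q$, where $W$ is a free product of cyclic groups and hence is residually finite. Sofic-by-amenable groups and direct limits of sofic groups are sofic \cite{ES06}. So $\Gamma_t$ is sofic.

Next, $H_k$ is the fundamental group of a finite graph of groups with finite edge groups. One vertex group is $Q$, which embeds in $\Gamma_t$, and the others are finite. By (i) and the Mayer--Vietoris sequence, the $n$-th homology of $H_k$ with coefficients in $L(\Gamma_t)$ has dimension zero for $n\geq2$. Homology commutes with direct limits, and a direct limit of modules of dimension zero has dimension zero \cite[Chapter~6]{L02}.

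(b) The $n$-fold direct products $(\Gamma_1)^n$ and $(\F_2)^n$ are W$^*$-equivalent. By the K\"unneth formula, all $\ell^2$-Betti numbers of the first vanish, while $\beta_n^{(2)}((\F_2)^n)=1$.

(c) The factor $L(\F_2)$ is not strongly $1$-bounded \cite{J07}. By \cite{Sh21}, the von Neumann algebra of a finitely presented sofic group with $\beta_1^{(2)}=0$ is strongly $1$-bounded.
\end{proof}

Thus finite presentation cannot be weakened to finite generation in the theorem of \cite{Sh21}. The way in which $\Gamma_t$ stays finitely generated while acquiring infinitely many torsion generators was suggested by Dunwoody's inaccessible group \cite{Du93}.

\subsection{Open problems}
Theorem~\ref{main} refutes one inclusion in the conjectured description of W$^*$-free groups. We have not been able to decide the other, namely whether every non-amenable ICC treeable group is W$^*$-free. Our examples rely on finite subgroups of unbounded order and on a limiting process, and we do not know whether a non-treeable W$^*$-free group can be torsion-free or finitely presented. Nor do we know whether the groups $\Gamma_t$ belong to $\mathcal{VC}$, or whether a W$^*$-free group can have $\beta_2^{(2)}>0$.

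\end{document}
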